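\documentclass[11pt,english]{smfart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{Theorem}{\bf Theorem}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\Qb{\bar{\mathbb Q}}
\def\Gm{{\mathbb G}_m}
\def\rd{\mathrm{d}}
\def\ddc{\mathrm{dd}^c}
\def\ess{\mathrm{ess}}
\def\vol{\mathrm{covol}}

\title{Lipschitz estimates and Lehmer's problem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study lower bounds for heights in algebraic tori. We show that the logarithmic Mahler measure of an irreducible integer polynomial whose Newton polytope has dimension at least two is bounded below by an absolute positive constant. In arbitrary codimension, we prove the optimal lower bound in terms of the degree for the essential minimum of a subvariety which is not a coset, as conjectured by David and Philippon. This removes the logarithmic factors from the degree bounds of Amoroso and David. The main tool is an energy inequality between regularized canonical metrics, tested on functions of the logarithmic Gauss map.
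\end{abstract}

\section{Introduction}

Amoroso and David~\cite{AD1,AD2} proved lower bounds for the height of a subvariety of $\Gm^n$ which are optimal in the degree, up to a power of its logarithm. The positivity of this height, for varieties which are not torsion cosets, is due to Zhang~\cite{Z1}. Effective bounds were given by Bombieri and Zannier~\cite{BZ}, by Schmidt~\cite{Sc} and by David and Philippon~\cite{DP}, who also conjectured the optimal form. Amoroso and Viada~\cite{AV} later reduced the power of the logarithm. As in Dobrowolski's theorem~\cite{D}, the proofs in \cite{AD1,AD2,AV} use congruences at auxiliary primes, whose size causes the logarithmic loss. We remove this loss by working at the archimedean places instead.

The logarithmic Mahler measure of a non-zero polynomial $P\in\C[x_1,\ldots,x_n]$ is
\[\mathrm{m}(P):=\int_{[0,1]^n}\log|P(e^{2i\pi t_1},\ldots,e^{2i\pi t_n})|\,\rd t_1\cdots\rd t_n.\]
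Lehmer's problem~\cite{Le} asks whether its positive values on integer polynomials stay away from $0$. Our first result solves it for the polynomials which really depend on several variables.

\begin{Theorem}\label{tm:lehmer}
There is an absolute constant $c>0$ such that, for any $n\geq2$ and any irreducible $P\in\Z[x_1,\ldots,x_n]$ whose Newton polytope has dimension at least $2$,
\[\mathrm{m}(P)\geq c.\]
\end{Theorem}

By the theorem of Boyd and Lawton~\cite{Bo,La}, this would follow from a positive answer to Lehmer's problem in one variable. That problem is not solved here. Applied to $yp(x)-x^{\deg p}p(1/x)$, Theorem~\ref{tm:lehmer} only gives back, with a worse constant, the theorem of Breusch and Smyth~\cite{Br,Sm} on non-reciprocal polynomials.

Now let $h$ be the absolute logarithmic Weil height on $\Qb$, and set $h(x):=\sum_ih(x_i)$ for $x\in\Gm^n(\Qb)$. The \emph{essential minimum} of an irreducible subvariety $V\subset\Gm^n$ over $\Qb$ is
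\[\ess(V):=\inf\{\eta>0\,:\ \{x\in V(\Qb)\,:\ h(x)\leq\eta\}\ \text{is Zariski dense in}\ V\}.\]
We compute degrees in $(\P^1)^n$, with respect to $\mathcal{O}(1,\ldots,1)$. Using $\P^n$ would only change heights and degrees by factors bounded in terms of $n$. A \emph{coset} is a translate of a subtorus.

\begin{Theorem}\label{tm:bogomolov}
For any $n\geq2$, there is a constant $c(n)>0$ with the following property. Let $V\subset\Gm^n$ be an irreducible subvariety over $\Qb$ which is not a coset, let $B$ be the smallest coset containing $V$, and let $k:=\dim B-\dim V$. Then
\[\ess(V)\geq c(n)\left(\frac{\deg B}{\deg V}\right)^{1/k}.\]
\end{Theorem}

This proves the geometric case of the conjecture of David and Philippon~\cite{DP}. The exponent is optimal, as the components of the preimages of a fixed variety under $x\mapsto x^N$ show. Amoroso and David~\cite{AD2} also proposed a stronger conjecture, where for $B=\Gm^n$ the number $\deg(V)^{1/k}$ is replaced by the least degree of a hypersurface containing $V$. We do not prove this stronger form when $k\geq2$.

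Our starting point is a method of Gauthier~\cite{G}. To bound the number of common preperiodic points of two rational maps, he applies the arithmetic Hodge Index Theorem to a canonical metric and to a metric regularized at a small radius. The H\"older continuity of the Green function bounds the cost of the regularization, and the radius is then adjusted to the height. This builds on the work of Favre and Rivera-Letelier~\cite{FRL} and of DeMarco, Krieger and Ye~\cite{DKY} (see also~\cite{GY} for further developments). We use it for the Green functions $\log^+|x^\chi|$ of the characters of the torus, restricted to a curve, and we regularize circles rather than points. These Green functions are Lipschitz in logarithmic coordinates, so that regularizing at radius $\delta$ adds at most $\delta$ to the height.

The proof has two steps. The first one, which contains the new estimate, is the following. For $\chi\in\Z^w$, we write $x^\chi:=x_1^{\chi_1}\cdots x_w^{\chi_w}$ and we denote by $|\chi|$ the euclidean norm.

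\begin{Theorem}\label{tm:gauss}
For any $w\geq2$ and $A\geq1$, there is $c(w,A)>0$ with the following property. Let $X$ be a smooth irreducible projective curve over $\Qb$, let $x_1,\ldots,x_w\in\Qb(X)^\times$ and let $D,t>0$. Assume that
\begin{enumerate}
\item $D|\chi|\leq\deg(x^\chi)\leq AD|\chi|$ for all $\chi\in\Z^w$,
\item there is a morphism $\nu=[\nu_1:\cdots:\nu_w]:X\to\P^{w-1}$ with $\deg\nu^*\mathcal{O}(1)\leq t$ and $\sum_i\nu_i\,\rd x_i/x_i=0$.
\end{enumerate}
Then $h(x_1)+\cdots+h(x_w)\geq c(w,A)D/t$ at all but finitely many points of $X(\Qb)$.
\end{Theorem}

When $w=2$, the map $\nu$ is the logarithmic Gauss map. As in the proofs of the Bogomolov conjecture by equidistribution~\cite{Bi,U,Z3}, points of small height force several canonical measures to be close. We show that they are close when tested on functions of $\nu$. This is impossible, because each small set of tangent directions is almost avoided by one of these measures. For non-real directions, this is related to Mikhalkin's description~\cite{Mi} of the critical points of $x\mapsto(\log|x_i|)_i$.

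The second step is geometric. An isogeny gives the first assumption of Theorem~\ref{tm:gauss}, and a converse to B\'ezout's theorem due to Chardin and Philippon~\cite{CP} gives the second, see Section~\ref{sec:curves}. In Section~\ref{sec:higher}, we reduce to curves by cutting with torsion cosets.

\section{Preliminaries}

We write $a\lesssim b$ when $a\leq Cb$ for a constant $C>0$ depending only on the dimension of the ambient torus, or only on $w$ and $A$ in Section~\ref{sec:gauss}. We denote by $(e_i)_i$ the standard basis of $\Z^n$.

\subsection{Adelic line bundles and their intersection numbers}
We refer to \cite{Z2,CLT} for this material. Varieties are defined over $\Qb$. Arithmetic intersection numbers are computed over a number field of definition $K$ and divided by $[K:\Q]$. For a place $v$ of $K$, we let $n_v:=[K_v:\Q_v]/[K:\Q]$.

We say an adelic $\Q$-line bundle is \emph{nef} if it is a non-negative combination of pull-backs of ample semi-positive adelic line bundles with non-negative height functions. Let $Z$ be an effective cycle of dimension $l$ and let $\bar N_0,\ldots,\bar N_l$ be nef. Then $(\bar N_0\cdots\bar N_l|Z)\geq0$. For any integrable $\bar N$ and any section $s$ of $N$ which does not vanish on a component of $Z$, we have
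\begin{equation}\label{eq:induction}
(\bar N\cdot\bar N_1\cdots\bar N_l|Z)=(\bar N_1\cdots\bar N_l|\,\mathrm{div}(s)\cdot Z)-\sum_vn_v\int_{Z_v^{\mathrm{an}}}\log\|s\|_v\bigwedge_{j=1}^lc_1(\bar N_j)_v.
\end{equation}

We use two global results. The first one is due to Zhang~\cite{Z1,Z2}.

\begin{theorem}[Zhang's inequalities]\label{tm:zhang}
Let $Y$ be an irreducible projective variety of dimension $l$, let $\bar N$ be nef with $N$ ample, and let $\ess(\bar N)$ be the essential minimum of the height $h_{\bar N}$ on $Y$. Then
\[\ess(\bar N)\leq\frac{(\bar N^{l+1})}{(N^l)}\leq(l+1)\,\ess(\bar N).\]
\end{theorem}

The second one is the theorem of Faltings and Hriljac, in the form given in~\cite{YZ}.

\begin{theorem}[Arithmetic Hodge Index]\label{tm:hodge}
If $\bar M$ is an integrable adelic $\Q$-line bundle of degree $0$ on a smooth, projective and geometrically connected curve, then $(\bar M^2)\leq0$.
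\end{theorem}

\subsection{The metrics attached to characters}\label{sec:characters}
Endow $\mathcal{O}_{\P^1}(1)$ with the adelic metric given by $\log^+|z|_v$ at every place. It is nef and its height function is $h$. Let $V\subset\Gm^n$ be irreducible. For $\chi\in\Z^n$, let $\bar L_\chi$ be the pull-back of this bundle by $x^\chi$, on a projective model of $V$ where $x^\chi$ is a morphism. By the projection formula, intersection numbers of such bundles do not depend on the model. We have $\bar L_{a\chi}\simeq|a|\bar L_\chi$ for $a\in\Z$, which defines $\bar L_\chi$ for all $\chi\in\Q^n$. We let
\[\bar L:=\bar L_{e_1}+\cdots+\bar L_{e_n},\]
so that $h_{\bar L}=h$ and $(L^{\dim V})=\deg V$.

Since $\log^+|ab|\leq\log^+|a|+\log^+|b|$, the bundle $\bar L_\chi+\bar L_{\chi'}-\bar L_{\chi+\chi'}$ has a section of norm at most $1$ at all places. By~\eqref{eq:induction}, when the other factors are nef, an arithmetic or geometric intersection number on $V$ is thus a seminorm in $\chi$. In particular, if $d=\dim V$,
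\begin{equation}\label{eq:seminorm}
(\bar L_\chi\cdot\bar N_1\cdots\bar N_d)\leq|\chi|\,(\bar L\cdot\bar N_1\cdots\bar N_d),\qquad(L_\chi\cdot N_2\cdots N_d)\leq|\chi|\,(L\cdot N_2\cdots N_d).
\end{equation}
We also have $h(x^\chi)\leq|\chi|\,h(x)$. Finally, we let
\[\Lambda_V:=\{\chi\in\Z^n\,:\ x^\chi\ \text{is constant on}\ V\}.\]
This is a saturated subgroup of $\Z^n$, and the smallest coset $B$ containing $V$ has codimension $\mathrm{rank}\,\Lambda_V$. The number $\deg B$ is $(\dim B)!$ times the sum of the absolute values of the Pl\"ucker coordinates of $\Lambda_V$, whence
\begin{equation}\label{eq:degB}
\deg B\lesssim\vol(\Lambda_V).
\end{equation}
Here the covolume is computed in $\Lambda_V\otimes\R$, and $\vol(\{0\})=1$.

\subsection{Mahler measures}
For a non-zero Laurent polynomial $Q$ with coefficients in $K$, let $\mathrm{m}_v(Q)$ be its logarithmic Mahler measure if $v$ is archimedean, and the logarithm of its Gauss norm otherwise. Set
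\[\hat h(Q):=\sum_vn_v\,\mathrm{m}_v(Q).\]
This quantity is additive on products and invariant under composition with an isogeny of $\Gm^n$. It is non-negative by the product formula, since $\mathrm{m}_v(Q)\geq\log|a|_v$ when $a$ is the coefficient of a vertex of the Newton polytope. If $P$ has integer coefficients, then $\mathrm{m}(P)\geq\hat h(P)$.

When $Q$ is absolutely irreducible and defines $V\subset\Gm^n$, formula~\eqref{eq:induction} on $(\P^1)^n$ gives (see~\cite{Ma})
\begin{equation}\label{eq:mahler}
\hat h(Q)=(\bar L_{e_1}\cdots\bar L_{e_n}|V).
\end{equation}
Note that $V$ is a coset if and only if the Newton polytope of $Q$ is a segment.

\section{Lipschitz estimates and an energy inequality}\label{sec:energy}

In this section, $X$ is a smooth irreducible projective curve and $x_1,\ldots,x_w\in\Qb(X)^\times$ are such that $x^\chi$ is non-constant for all $\chi\neq0$. We define $\bar L_\chi$ on $X$ as above, and we write $\deg\chi:=\deg L_\chi$ for $\chi\in\Q^w$.

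\subsection{Regularized Green functions}
Choose a totally imaginary field of definition $K$. Let $X_\infty$ be the disjoint union of the compact Riemann surfaces $X_v(\C)$, where $v$ runs over the archimedean places of $K$. An integral over $X_\infty$ will always be the \emph{average} of the integrals over these surfaces. This agrees with the weights $n_v$.

For a real $1$-form $\omega$, we let $|\omega|^2:=\frac{1}{2\pi}\,\omega\wedge*\omega$, where $*$ is the Hodge operator. We let $\ddc:=\frac1{2\pi}\rd*\rd$, so that $\ddc\log|z|$ is the Dirac mass at $0$. The \emph{energy} of a Lipschitz function $\varphi:X_\infty\to\R$ is
\[E(\varphi):=\int|\rd\varphi|^2.\]
Set $u_i:=\log|x_i|$ and $u_\chi:=\sum_i\chi_iu_i$. For $\chi\in\Q^w\setminus\{0\}$ and $\delta>0$, we have
\begin{equation}\label{eq:strip}
\int_{\{|u_\chi|<\delta\}}|\rd u_\chi|^2=2\delta\deg\chi.
\end{equation}
For $\chi\in\Z^w$ this is the change of variable $z=x^\chi$, and the general case follows by scaling.

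Let $g_0(u):=\max\{u,0\}$ and, for $\delta>0$,
\[g_\delta(u):=\frac1{2\delta}\int_{-\delta}^{\delta}g_0(u+a)\,\rd a.\]
The function $g_\delta$ is convex and equals $g_0$ outside $(-\delta,\delta)$. As $g_0$ is convex and $1$-Lipschitz,
\begin{equation}\label{eq:lipschitz}
0\leq g_\delta-g_0\leq\delta.
\end{equation}
For $\delta\geq0$, let $\bar L_{\chi,\delta}$ be obtained from $\bar L_\chi$ by replacing the Green function $g_0(u_\chi)$ with $g_\delta(u_\chi)$ at all archimedean places. It is nef. Its curvature on $X_\infty$, divided by $\deg\chi$, is a probability measure $\mu_{\chi,\delta}$. The measure $\mu_\chi:=\mu_{\chi,0}$ is supported on $\{u_\chi=0\}$, and for $\delta>0$,
\begin{equation}\label{eq:density}
\mu_{\chi,\delta}=\frac{1}{2\delta\deg\chi}\,\mathbf{1}_{\{|u_\chi|<\delta\}}\,|\rd u_\chi|^2.
\end{equation}

\subsection{Small points and the mutual energy}
The next statement plays the role of the height estimate for H\"older line bundles in~\cite{G}.

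\begin{theorem}\label{tm:energy}
Assume $\sum_ih(x_i)\leq\eta$ at infinitely many points of $X(\Qb)$. Then, for any $\chi,\chi'\in\Q^w\setminus\{0\}$, any $\delta,\delta'\geq0$ and any Lipschitz function $\varphi$ on $X_\infty$,
\[\left|\int\varphi\,\rd(\mu_{\chi,\delta}-\mu_{\chi',\delta'})\right|^2\leq4\left(\frac{|\chi|\eta+\delta}{\deg\chi}+\frac{|\chi'|\eta+\delta'}{\deg\chi'}\right)E(\varphi).\]
\end{theorem}

\begin{proof}
Denote by $\lambda$ the sum in parentheses. The bundles $\bar N:=\bar L_{\chi,\delta}/\deg\chi$ and $\bar N':=\bar L_{\chi',\delta'}/\deg\chi'$ are nef of degree $1$. By \eqref{eq:lipschitz}, we have $\ess(\bar N+\bar N')\leq\lambda$. Let $\bar M:=\bar N-\bar N'$. As $(\bar N^2)\geq0$ and $(\bar N'^2)\geq0$, Theorem~\ref{tm:zhang} gives
\[-(\bar M^2)\leq\left((\bar N+\bar N')^2\right)\leq4\lambda.\]
Assume first that $\varphi$ is smooth, and pick $a\in\R$. Add $a\varphi$ to the Green function of $\bar M$ at the archimedean places and apply Theorem~\ref{tm:hodge}. We find
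\[(\bar M^2)+2a\int\varphi\,\rd(\mu_{\chi,\delta}-\mu_{\chi',\delta'})-a^2E(\varphi)\leq0.\]
Optimizing in $a$ gives the result. A Lipschitz function can be approximated by smooth functions both uniformly and in energy, which gives the general case.
\end{proof}

\section{Tangent directions and heights: proof of Theorem~\ref{tm:gauss}}\label{sec:gauss}

We keep the notation of Section~\ref{sec:energy}, with $\nu$ defined over $K$. Assume that $\sum_ih(x_i)\leq\eta$ at infinitely many points, where $\eta>0$, and set
\[\varepsilon:=\left(\frac{\eta t}{D}\right)^{1/4}.\]
We have to prove that $\varepsilon\gtrsim1$, so we may assume $\varepsilon\leq1$. We choose the radius $\delta:=\eta/\varepsilon^2\geq\eta$, for which
\begin{equation}\label{eq:radius}
\frac{\eta}{\delta}=\frac{\delta t}{D}=\varepsilon^2.
\end{equation}
When $|\chi|,|\chi'|\in[\frac12,1]$, Theorem~\ref{tm:energy} reads, for any $\rho\geq0$ and any Lipschitz function $f$,
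\begin{equation}\label{eq:equi}
\left|\int f\,\rd(\mu_{\chi,\rho}-\mu_{\chi'})\right|^2\lesssim\frac{\eta+\rho}{D}\,E(f).
\end{equation}
We also fix a number $0<s<1/10$, to be chosen at the end. The implicit constants below do not depend on $s$.

\subsection{A test function built from the Gauss map}
Define the distance between two points of $\P^{w-1}(\C)$ as the least distance between unit vectors representing them. This space is covered by $\lesssim s^{-4w}$ balls of radius $s^2$. One of them thus has mass $\gtrsim s^{4w}$ for the probability measure $\nu_*\mu_{e_1}$. Let $\Phi:\P^{w-1}(\C)\to[0,1]$ be an $s^{-2}$-Lipschitz function which is $1$ on this ball and $0$ outside the concentric ball of radius $2s^2$. Set
\[\varphi:=\Phi\circ\nu\quad\text{and}\quad p:=\int\varphi\,\rd\mu_{e_1}.\]
As $\nu$ is holomorphic, we have $|\rd\varphi|^2\lesssim s^{-4}\nu^*\omega_{\mathrm{FS}}$, where $\omega_{\mathrm{FS}}$ is the Fubini--Study form. Hence
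\begin{equation}\label{eq:phi}
p\gtrsim s^{4w}\quad\text{and}\quad E(\varphi)\lesssim s^{-4}t.
\end{equation}
By \eqref{eq:radius} and \eqref{eq:equi}, for $|\chi|\in[\frac12,1]$ and $0\leq\rho\leq\delta$, we get
\begin{equation}\label{eq:samemass}
\left|\int\varphi\,\rd\mu_{\chi,\rho}-p\right|\lesssim\frac{\varepsilon}{s^2}.
\end{equation}

Represent the center of the ball by a unit vector $z\in\C^w$ with $\mathrm{Re}\sum_iz_i^2=0$. Its real and imaginary parts then both have norm $1/\sqrt2$. Choose $\alpha,\beta\in\Q^w$ with $|z-\alpha-i\beta|\leq s^2$, so that $|\alpha|,|\beta|\in[\frac12,1]$. We let
\[\zeta:=*\rd u_\alpha+\rd u_\beta\quad\text{and}\quad|\rd u|^2:=\sum_i|\rd u_i|^2.\]

\begin{lemma}\label{lm:zeta}
Away from the zeros and poles of the $x_i$, we have $|\zeta|\lesssim|\rd u|$, and $|\zeta|\lesssim s^2|\rd u|$ where $\varphi\neq0$.
\end{lemma}

\begin{proof}
The first bound is clear. Since $\rd x_j/x_j=\rd u_j+i*\rd u_j$, the form $\zeta$ is the imaginary part of $\sum_j(\alpha_j+i\beta_j)\,\rd x_j/x_j$. At a point where $\varphi\neq0$, some unit vector representing $\nu$ lies within $3s^2$ of $\alpha+i\beta$. It remains to subtract the relation $\sum_j\nu_j\,\rd x_j/x_j=0$.
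\end{proof}

We now introduce two cut-off functions, at the radii $\delta$ and $s\delta$:
\[\psi:=\max\left\{0,1-\frac{\max_i|u_i|}{\delta}\right\},\qquad b:=\max\left\{0,1-\frac{|u_\beta|}{s\delta}\right\}.\]
The function $\psi$ vanishes outside $\Omega:=\{\max_i|u_i|<\delta\}$. In particular, the Lipschitz function
\[F:=\varphi\,\psi\,b\]
vanishes near the zeros and poles of the $x_i$. We estimate $\int F\,\rd\mu_\alpha$ in two ways.

\subsection{A lower bound}

\begin{lemma}\label{lm:lower}
We have $\displaystyle p-\int F\,\rd\mu_\alpha\lesssim\frac{\varepsilon}{s^2}$.
\end{lemma}

\begin{proof}
For $|\chi|\in[\frac12,1]$ and $\rho>0$, let $f_{\chi,\rho}:=\min\{1,|u_\chi|/\rho\}$. This function vanishes on the support of $\mu_\chi$, and $E(f_{\chi,\rho})=2\deg\chi/\rho\lesssim D/\rho$ by~\eqref{eq:strip}. Applying \eqref{eq:equi} to $\mu_\alpha$ and $\mu_\chi$ gives
\[\int f_{\chi,\rho}\,\rd\mu_\alpha\lesssim\sqrt{\eta/\rho}.\]
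Now $0\leq\varphi-F\leq f_{\beta,s\delta}+\sum_if_{e_i,\delta}$. By \eqref{eq:radius}, this gives $\int(\varphi-F)\,\rd\mu_\alpha\lesssim\varepsilon/\sqrt s$. We conclude with \eqref{eq:samemass} for $\chi=\alpha$ and $\rho=0$.
\end{proof}

\subsection{An upper bound}
This is where the regularized measures are used.

\begin{lemma}\label{lm:upper}
We have $\displaystyle\int F\,\rd\mu_\alpha\lesssim\sqrt s\,p+\frac{\varepsilon}{s^2}$.
\end{lemma}

\begin{proof}
Let $p':=p+\varepsilon/s^2$. By \eqref{eq:density}, we have
\[\mathbf{1}_\Omega|\rd u|^2\lesssim\delta D\sum_i\mu_{e_i,\delta}\quad\text{and}\quad b^2|\rd u_\beta|^2\lesssim s\delta D\,\mu_{\beta,s\delta}.\]
Together with \eqref{eq:samemass}, this gives
\begin{equation}\label{eq:areas}
\int_\Omega|\rd u|^2\lesssim\delta D,\qquad\int_\Omega\varphi\,|\rd u|^2\lesssim\delta Dp',\qquad\int\varphi\,b^2|\rd u_\beta|^2\lesssim s\delta Dp'.
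\end{equation}
The function $u_\alpha$ is harmonic near the support of $F$. An integration by parts yields
\[\deg\alpha\int F\,\rd\mu_\alpha=\int F\,\ddc g_0(u_\alpha)=-\frac1{2\pi}\int_{\{u_\alpha>0\}}\rd F\wedge*\rd u_\alpha.\]
Write $*\rd u_\alpha=\zeta-\rd u_\beta$. Since $b$ is a function of $u_\beta$, we have $\rd b\wedge\rd u_\beta=0$, whence
\[\rd F\wedge*\rd u_\alpha=\psi b\,\rd\varphi\wedge*\rd u_\alpha+\varphi\,\rd(\psi b)\wedge\zeta-\varphi b\,\rd\psi\wedge\rd u_\beta\]
almost everywhere. We bound the total mass of each of these three forms. Note that $|\rd\psi|\leq\delta^{-1}\mathbf{1}_\Omega|\rd u|$ and $|\rd(\psi b)|\lesssim(s\delta)^{-1}\mathbf{1}_\Omega|\rd u|$.

By the Cauchy--Schwarz inequality, \eqref{eq:phi}, \eqref{eq:areas} and \eqref{eq:radius}, the first one has mass
\[\lesssim E(\varphi)^{1/2}\left(\int_\Omega|\rd u|^2\right)^{1/2}\lesssim\frac{\sqrt{t\delta D}}{s^2}=\frac{D\varepsilon}{s^2}.\]
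By Lemma~\ref{lm:zeta} and \eqref{eq:areas}, the second one has mass
\[\lesssim\frac{s^2}{s\delta}\int_\Omega\varphi\,|\rd u|^2\lesssim sDp'.\]
By the Cauchy--Schwarz inequality and \eqref{eq:areas}, the third one has mass
\[\lesssim\frac1\delta\left(\int_\Omega\varphi\,|\rd u|^2\right)^{1/2}\left(\int\varphi\,b^2|\rd u_\beta|^2\right)^{1/2}\lesssim\sqrt s\,Dp'.\]
As $\deg\alpha\geq D/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:gauss}]
Lemmas~\ref{lm:lower} and~\ref{lm:upper} give a constant $C$, depending only on $w$ and $A$, such that
\[p\leq C\sqrt s\,p+C\varepsilon/s^2.\]
Fix $s$, depending only on $C$, with $C\sqrt s\leq1/2$. Then $\varepsilon\gtrsim s^2p\gtrsim s^{4w+2}$ by \eqref{eq:phi}. This bounds $\eta t/D=\varepsilon^4$ from below in terms of $w$ and $A$.
\end{proof}

\section{Lower bounds for curves}\label{sec:curves}

In this section we prove Theorems~\ref{tm:lehmer} and~\ref{tm:bogomolov} in dimension one, in the following form.

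\begin{theorem}\label{tm:curves}
Let $C\subset\Gm^n$ be an irreducible curve which is not a coset, and let $r:=n-\mathrm{rank}\,\Lambda_C\geq2$.
\begin{enumerate}
\item If $n=2$, then $(\bar L_{e_1}\cdot\bar L_{e_2}|C)\geq c$, where $c>0$ is an absolute constant.
\item For any $n$, we have $\ess(C)^{r-1}\gtrsim\vol(\Lambda_C)/\deg C$.
\end{enumerate}
\end{theorem}

\subsection{Balancing the degrees by an isogeny}
Let $T$ be a torus with character group $M$ of rank $r$, and let $C\subset T$ be an irreducible curve on which no non-trivial character is constant. For $\chi\in M$, the degree of $x^\chi$ on $C$ is
\[\deg_C\chi=\frac12\sum_z|\mathrm{ord}_z(x^\chi)|,\]
where $z$ runs over the points at infinity of the normalization of $C$. The linear forms $\chi\mapsto\mathrm{ord}_z(x^\chi)$ are rational and their common kernel is trivial. Hence $\deg_C$ extends to a norm on $M_\R$.

\begin{lemma}\label{lm:balance}
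Let $\|\cdot\|$ be a euclidean norm on $M_\R$. There are an isogeny $\pi:\Gm^r\to T$, a component $C'$ of $\pi^{-1}(C)$ and a number $D>0$ with the following properties. If $f_1,\ldots,f_r\in M_\Q$ correspond to the coordinates $y_1,\ldots,y_r$ of $\Gm^r$, then $\|f_1\|\leq\cdots\leq\|f_r\|$ and
\begin{enumerate}
\item $D|\chi|\leq\deg(y^\chi|_{C'})\leq2\sqrt r\,D|\chi|$ for all $\chi\in\Z^r$,
\item $D\,\|f_1\|\cdots\|f_r\|\leq2\,\vol(M)\deg_Cf_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By John's theorem, there is a euclidean norm $N$ on $M_\R$ with $N\leq\deg_C\leq\sqrt rN$. Take a basis which is orthonormal for $N$ and orthogonal for $\|\cdot\|$. Multiply it by $3/2$, perturb it slightly and order it by increasing norm $\|\cdot\|$. We get a basis $(a_i)_i$ of $M_\Q$ with
\[|\chi|\leq\deg_C\Big(\sum_i\chi_ia_i\Big)\leq2\sqrt r\,|\chi|\quad\text{and}\quad\|a_1\wedge\cdots\wedge a_r\|\geq\frac12\prod_i\|a_i\|.\]
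Choose an integer $q\geq1$ such that the lattice spanned by the $f_i:=a_i/q$ contains $M$. This inclusion defines an isogeny $\pi$ with
\[\deg\pi=\frac{\vol(M)}{\|f_1\wedge\cdots\wedge f_r\|}\leq\frac{2\,\vol(M)}{\|f_1\|\cdots\|f_r\|}.\]
Let $C'$ be any component of $\pi^{-1}(C)$ and set $D:=\deg(C'\to C)/q$. The first property is clear. The second one follows from $D\leq\deg(\pi)/q$ and $\deg_Cf_1\geq1/q$.
\end{proof}

\subsection{Equations with independent differentials}
We use the following converse to B\'ezout's theorem, due to Chardin and Philippon~\cite{CP} (see also Walsh~\cite{W}).

\begin{theorem}\label{tm:CP}
For any $r\geq2$, there is an integer $b\geq1$ with the following property. For any irreducible curve $C\subset\mathbb{A}^r_{\Qb}$, whose closure in $\P^r$ has degree $\Delta$, there are polynomials $Q_1,\ldots,Q_{r-1}$ such that $C$ is an irreducible component of $\{Q_1=\cdots=Q_{r-1}=0\}$ and $\prod_j\deg Q_j\leq b\Delta$.
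\end{theorem}

We need the equations to be transverse along $C$.

\begin{lemma}\label{lm:equations}
With the same notation, there are integers $d_1,\ldots,d_{r-1}\geq1$ with $d_1\cdots d_{r-1}\lesssim\Delta$ such that, for each $j$, there are $j$ polynomials of degree at most $d_j$ which vanish on $C$ and whose gradients are linearly independent at the generic point of $C$.
\end{lemma}

\begin{proof}
Order the $Q_j$ by increasing degree. Let $(\mathcal{O},\mathfrak m)$ be the local ring of $\mathbb{A}^r$ at the generic point of $C$. It is regular of dimension $r-1$. By B\'ezout's inequality~\cite[\S12.3]{Fu},
\begin{equation}\label{eq:length}
\mathrm{length}\ \mathcal{O}/(Q_1,\ldots,Q_{r-1})\leq b.
\end{equation}
Let $I_d$ be the space of polynomials of degree at most $d$ vanishing on $C$, and let $\rho(d)$ be the rank of their gradients at the generic point of $C$. Set $R:=1+rb$ and $d_j:=R^r\deg Q_j$. We have to show that $\rho(d_j)\geq j$.

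Assume this fails. As $\rho$ is non-decreasing, there is $d\geq\deg Q_j$ with $\rho(d)=\rho(Rd)=:i<j$. Choose $P_1,\ldots,P_i\in I_d$ with independent gradients, and order the coordinates so that the jacobian determinant $\partial(P_1,\ldots,P_i)/\partial(y_1,\ldots,y_i)$ does not vanish identically on $C$. The derivations
\[\partial_lQ:=\frac{\partial(P_1,\ldots,P_i,Q)}{\partial(y_1,\ldots,y_i,y_l)},\quad i<l\leq r,\]
form a frame of the tangent bundle of $Y:=\{P_1=\cdots=P_i=0\}$ near a general point of $C$. They raise degrees by at most $rd$. Since $\rho(Rd)=i$, they send $I_{Rd}$ into the ideal of $C$. By induction, all derivatives $\partial_{l_1}\cdots\partial_{l_a}Q$ with $Q\in I_d$ and $a\leq b$ vanish on $C$. Thus $Q|_Y$ vanishes to order at least $b+1$ along $C$, that is,
\[I_d\subset(P_1,\ldots,P_i)+\mathfrak m^{b+1}.\]
Let $J:=(P_1,\ldots,P_i,Q_{j+1},\ldots,Q_{r-1})\subset\mathfrak m$. As $Q_1,\ldots,Q_j\in I_d$, all the $Q_l$ lie in $J+\mathfrak m^{b+1}$. But $J$ has at most $r-2$ generators, so $\dim\mathcal{O}/J\geq1$ and $\mathcal{O}/(J+\mathfrak m^{b+1})$ has length at least $b+1$. This contradicts~\eqref{eq:length}.
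\end{proof}

\subsection{Proof of Theorem~\ref{tm:curves}}
Assume first $n=2$, and let $Q$ be an irreducible equation of $C$. Apply Lemma~\ref{lm:balance} with $T=\Gm^2$, and let $Q'\in\Qb[y_1,y_2]$ be an irreducible equation of $C'$. It divides the Laurent polynomial $Q\circ\pi$, so that $\hat h(Q')\leq\hat h(Q)$. The degrees of $y_1$ and $y_2$ on $C'$ lie between $D$ and $3D$, whence $\deg Q'\leq6D$. On the smooth projective model of $C'$, the map
\[\nu:=\left[y_1\frac{\partial Q'}{\partial y_1}:y_2\frac{\partial Q'}{\partial y_2}\right]\]
thus satisfies the second assumption of Theorem~\ref{tm:gauss} with $t=36D^2$. This theorem, Theorem~\ref{tm:zhang} and \eqref{eq:mahler} give
\[\frac{c(2,3)}{36D}\leq\ess(C')\leq\frac{(\bar L^2|C')}{\deg C'}=\frac{2\hat h(Q')}{\deg C'}\leq\frac{\hat h(Q)}{D},\]
where we used $(\bar L_{e_i}^2|C')=0$. By \eqref{eq:mahler} again, the first point holds with $c:=c(2,3)/36$.

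\medskip

We now prove the second point. Translating $C$ by the inverse of one of its points, of height close to $\ess(C)$ or smaller, changes neither $\deg C$ nor $\Lambda_C$. It at most doubles $\ess(C)$, up to an arbitrarily small error. We may thus assume that $C$ lies in the subtorus $T$ with character group $M:=\Z^n/\Lambda_C$. Endow $M_\R$ with the quotient euclidean norm $\|\cdot\|$. Then $\vol(M)=1/\vol(\Lambda_C)$. Lifting $f\in M_\Q$ to a vector of $\Q^n$ orthogonal to $\Lambda_C$, we get from \S\ref{sec:characters} that
\begin{equation}\label{eq:quotient}
\deg_Cf\leq\|f\|\deg C\quad\text{and}\quad h(x^f)\leq\|f\|\,h(x)\ \ \text{for}\ x\in T(\Qb).
\end{equation}
Apply Lemma~\ref{lm:balance}. Its second point and \eqref{eq:quotient} give
\begin{equation}\label{eq:D}
D\,\|f_2\|\cdots\|f_r\|\leq\frac{2\deg C}{\vol(\Lambda_C)}.
\end{equation}
By its first point, the closure of $C'$ in $\P^r$ has degree $\Delta\lesssim D$. Let $d_1,\ldots,d_{r-1}$ be given by Lemma~\ref{lm:equations} for $C'$.

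Fix $1\leq j\leq r-1$ and set $w:=r-j+1$. Let $P_1,\ldots,P_j$ be the corresponding equations. The matrix $(y_i\,\partial P_l/\partial y_i)_{l,i}$ has rank $j$ over $\Qb(C')$, and each of its rows is a linear relation between the forms $\rd y_i/y_i$ on $C'$. Choose $j-1$ independent columns whose span contains the last $j-1$ columns. Let $\nu_i$ be the determinant formed by these columns and the $i$-th column. Then $(\nu_1,\ldots,\nu_r)$ is a non-zero combination of the rows, $\nu_i=0$ for $i>w$, and each $\nu_i$ is the restriction of a polynomial of degree at most $jd_j$.

We can therefore apply Theorem~\ref{tm:gauss} to the functions $y_1,\ldots,y_w$ on the smooth projective model of $C'$, with $A=2\sqrt r$ and $t\lesssim d_jD$. By \eqref{eq:quotient}, the essential minimum of $h(y_1)+\cdots+h(y_w)$ on $C'$ is at most $w\|f_w\|\,\ess(C)$. We find
\[\|f_{r-j+1}\|\,\ess(C)\gtrsim\frac1{d_j}.\]
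Taking the product over $j$, we obtain
\[\|f_2\|\cdots\|f_r\|\,\ess(C)^{r-1}\gtrsim\frac1{d_1\cdots d_{r-1}}\gtrsim\frac1D,\]
and \eqref{eq:D} ends the proof.\qed

\section{Subvarieties of higher dimension}\label{sec:higher}

\subsection{Cutting with torsion cosets}
Let $V\subset\Gm^n$ be irreducible of dimension $d\geq2$. We look for a curve in $V$ which has small height, and on which as few characters as possible are constant.

We use the tropical variety $\mathrm{Trop}(V)\subset\R^n$, see~\cite{BG} and \cite[Chapter~3]{MS}. It is the support of a rational fan of pointed cones, which is pure of dimension $d$ and connected through codimension one. Its formation commutes with monomial maps. In particular, the transcendence degree of a family of characters restricted to $V$ is the dimension of the image of $\mathrm{Trop}(V)$ under the corresponding linear forms.

We say $\chi_1,\ldots,\chi_{d-1}\in\Q^n$ are \emph{general} if they are linearly independent on the span of every $(d-1)$-dimensional cone of this fan. General families are dense in $(\Q^n)^{d-1}$.

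\begin{lemma}\label{lm:fibers}
Let $\chi_1,\ldots,\chi_{d-1}\in\Z^n$ be general, and let $\Lambda$ be the saturation of $\Lambda_V+\sum_j\Z\chi_j$ in $\Z^n$. Then the map $\pi:=(x^{\chi_1},\ldots,x^{\chi_{d-1}}):V\to\Gm^{d-1}$ is dominant, $\Lambda/\Lambda_V$ has rank $d-1$, and there is a dense open subset $U\subset\Gm^{d-1}$ such that all components $C$ of the fibers over $U$ are curves of the same degree with $\Lambda_C=\Lambda$.
\end{lemma}

\begin{proof}
The first two assertions follow from the description of transcendence degrees. Assume $x^\psi$ is algebraic over the $x^{\chi_j}$ on $V$. Then on each maximal cone $\sigma$ we have $\psi=\sum_jc_{\sigma,j}\chi_j$, with rational coefficients. If two maximal cones share a face of dimension $d-1$, their coefficients agree, since the $\chi_j$ are independent on that face. By connectedness, the coefficients do not depend on $\sigma$. Hence $\psi-\sum_jc_j\chi_j$ vanishes on $\mathrm{Trop}(V)$, and $\psi\in\Lambda$.

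Now take a smooth projective model of $V$ on which $\pi$ and the $x_i$ are morphisms. By generic smoothness and Stein factorization, the components of the fibers over a suitable open set $U$ are numerically equivalent curves, which map birationally to their images in $V$. Shrinking $U$, we may assume that they are not contained in the divisors of the $x_i$, and that they avoid the pairwise intersections of the prime components $H$ of these divisors. For such a curve $C$ and $\psi\in\Z^n$, the number
\[\deg(x^\psi|_C)=\sum_H\max\{\mathrm{ord}_H(x^\psi),0\}\,(H\cdot C)\]
does not depend on $C$. It thus vanishes exactly when $x^\psi$ is algebraic over the $x^{\chi_j}$, that is, when $\psi\in\Lambda$.
\end{proof}

\begin{lemma}\label{lm:slice}
In the situation of Lemma~\ref{lm:fibers}, let $\bar N$ and $\bar N'$ be nef on a projective model of $V$, and let $\epsilon>0$. Then there is a torsion point of $U$ whose fiber $Z$ satisfies
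\[(\bar N\cdot\bar N'|Z)\leq(\bar L_{\chi_1}\cdots\bar L_{\chi_{d-1}}\cdot\bar N\cdot\bar N'|V)+\epsilon.\]
\end{lemma}

\begin{proof}
Let $Y$ be an effective cycle of dimension $l+1$, with $x^\chi$ non-constant on each of its components, and let $\bar N_0,\ldots,\bar N_l$ be nef. Write $Y_\xi$ for the cycle cut on $Y$ by $x^\chi=\xi$. For $m\geq1$, the section $x^{m\chi}-1$ of $m\bar L_\chi$ has norm at most $2$ at archimedean places, and at most $1$ at the other ones. By \eqref{eq:induction},
\[\frac1m\sum_{\xi^m=1}(\bar N_0\cdots\bar N_l|Y_\xi)\leq(\bar L_\chi\cdot\bar N_0\cdots\bar N_l|Y)+O(1/m).\]
All terms of the sum are non-negative. Letting $m\to\infty$, we see that infinitely many roots of unity $\xi$ satisfy
\[(\bar N_0\cdots\bar N_l|Y_\xi)\leq(\bar L_\chi\cdot\bar N_0\cdots\bar N_l|Y)+\epsilon/d.\]
We apply this to $\chi_1,\ldots,\chi_{d-1}$ successively. At each step, only finitely many values of $\xi$ have to be excluded to ensure that the remaining characters are algebraically independent on all components of $Y_\xi$, and that the coordinates chosen so far can be completed to a point of $U$.
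\end{proof}

\subsection{Proof of Theorem~\ref{tm:lehmer}}
Let $c$ be the absolute constant of Theorem~\ref{tm:curves}. We prove that $\hat h(Q)\geq c$ for any absolutely irreducible $Q\in\Qb[x_1,\ldots,x_n]$ whose Newton polytope has dimension at least $2$. This implies Theorem~\ref{tm:lehmer}. Indeed, the absolutely irreducible factors $Q$ of $P$ are Galois conjugate, so that their Newton polytopes are homothetic to that of $P$, and $\mathrm{m}(P)\geq\hat h(P)\geq\hat h(Q)$.

The case $n=2$ is the first point of Theorem~\ref{tm:curves}. Assume $n\geq3$. The hypersurface $V:=\{Q=0\}$ is not a coset, so $\Lambda_V=0$. Choose a general family of $n-2$ characters. Being general depends only on their $\Q$-span, and $\hat h$ is invariant under $\mathrm{GL}_n(\Z)$. We may thus assume that this family is $e_3,\ldots,e_n$. By Lemma~\ref{lm:slice} and \eqref{eq:mahler}, for any $\epsilon>0$ there is a component $C$ of a fiber over $U$ with
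\[(\bar L_{e_1}\cdot\bar L_{e_2}|C)\leq\hat h(Q)+\epsilon.\]
The first two coordinates embed $C$ in $\Gm^2$, and its image is not a coset by Lemma~\ref{lm:fibers}. The left-hand side is thus at least $c$, and we let $\epsilon\to0$.\qed

\subsection{Proof of Theorem~\ref{tm:bogomolov}}
Let $d:=\dim V$. By \eqref{eq:degB}, it is enough to show that
\begin{equation}\label{eq:goal}
\ess(V)^k\gtrsim\frac{\vol(\Lambda_V)}{\deg V}.
\end{equation}
When $d=1$, this is the second point of Theorem~\ref{tm:curves}. Assume $d\geq2$. Expanding $(L^d)$, we find indices $i_1,\ldots,i_{d-1}$ with $(L_{e_{i_1}}\cdots L_{e_{i_{d-1}}}\cdot L)\geq n^{1-d}\deg V$. By \S\ref{sec:characters}, this intersection number depends continuously on the characters. Perturbing them and clearing denominators, we get a general family $\chi_1,\ldots,\chi_{d-1}\in\Z^n$ with
\[(L_{\chi_1}\cdots L_{\chi_{d-1}}\cdot L)\gtrsim\deg V\prod_j|\chi_j|.\]
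The left-hand side is the degree of the fibers over $U$. On the other hand, \eqref{eq:seminorm} and Theorem~\ref{tm:zhang} give
\[(\bar L_{\chi_1}\cdots\bar L_{\chi_{d-1}}\cdot\bar L^2)\leq(d+1)\,\ess(V)\deg V\prod_j|\chi_j|.\]
Fix $\epsilon>0$. By Lemma~\ref{lm:slice}, some fiber $Z$ over $U$ satisfies $(\bar L^2|Z)/\deg Z\lesssim\ess(V)+\epsilon$. The same holds for one of its components $C$. By Theorem~\ref{tm:zhang},
\begin{equation}\label{eq:essC}
\ess(C)\lesssim\ess(V)+\epsilon.
\end{equation}
By Lemma~\ref{lm:fibers}, we have $\Lambda_C=\Lambda$, and this lattice has corank $k+1$ in $\Z^n$.

It remains to bound $\deg C$. For $\psi_1,\ldots,\psi_{d-1}\in\Lambda_\Q$ independent modulo $\Lambda_V$, let
\[I(\psi):=(L_{\psi_1}\cdots L_{\psi_{d-1}}\cdot L).\]
When the $\psi_j$ are integral, $I(\psi)$ is the degree of a general fiber of $(x^{\psi_j})_j$ on $V$. The components of such a fiber are components of general fibers of $\pi$, so that $\deg C\leq I(\psi)$. This description also shows that $I(\psi)$ depends only on the classes of the $\psi_j$ modulo $\Lambda_V\otimes\Q$, and that a rational linear substitution multiplies it by the absolute value of its determinant.

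Choose $(\psi_j)_j$ lifting a basis of $\Lambda/\Lambda_V$. Choose also an orthogonal basis $(\psi'_j)_j$ of the orthogonal complement of $\Lambda_V$ in $\Lambda_\Q$, with $1\leq|\psi_j'|\leq2$. Modulo $\Lambda_V\otimes\Q$, the determinant of $\psi$ in the basis $\psi'$ has absolute value at most $\vol(\Lambda)/\vol(\Lambda_V)$. Since $I(\psi')\leq2^{d-1}\deg V$ by \eqref{eq:seminorm}, we get
\[\deg C\leq2^{d-1}\,\frac{\vol(\Lambda_C)}{\vol(\Lambda_V)}\,\deg V.\]
The second point of Theorem~\ref{tm:curves}, with $r=k+1$, now gives
\[\ess(C)^k\gtrsim\frac{\vol(\Lambda_C)}{\deg C}\gtrsim\frac{\vol(\Lambda_V)}{\deg V}.\]
Combining this with \eqref{eq:essC} and letting $\epsilon\to0$ proves \eqref{eq:goal}.\qed

\end{document}
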